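\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\sn}{\mathsf s}
\newcommand{\cs}{\mathsf c}
\newcommand{\dd}{\,\mathrm d}

\title[Magnetic ground states on curved surfaces]{Symmetry and uniqueness of
ground states for magnetic nonlinear Schr\"odinger equations on the sphere and
the hyperbolic plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the ground states of
$$
 \nabla^*\nabla u+\lambda u=|u|^{p-1}u
$$
in a constant magnetic field $B>0$ on the round sphere and on the hyperbolic
plane. For every field, every $p>1$ and every $\lambda$ for which the linear
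part is coercive, each ground state has a modulus that decreases radially from
one point and a phase that is parallel along the geodesics from that point.
It has no vortex in the hyperbolic plane, and on the sphere all its vortices
coincide. Up to the choice of the point and a constant phase, the ground state
is unique on the hyperbolic plane for all these parameters, and on the sphere
when $\lambda\le2B^2$. The symmetry is the equality case of a comparison
theorem: the sharp magnetic interpolation inequality of the model holds for
every field $b\ge B$ on complete simply connected surfaces with $K\le-1$ and,
after normalization of the area, on closed surfaces with $K\ge1$. The proofs use
the magnetic flux through superlevel sets, a truncated Riccati equation and a
generalized Pohozaev function.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $M$ be a complete, connected, oriented surface with Gauss curvature $K$,
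and let $L\to M$ be a Hermitian line bundle with a smooth unitary connection
$\nabla$. We consider the stationary magnetic Schr\"odinger equation
\begin{equation}\label{eq:main}
 \nabla^*\nabla u+\lambda u=|u|^{p-1}u,\qquad 1<p<\infty,
\end{equation}
in the space
$$
 X:=\{u\in L^2(M;L):\ \nabla u\in L^2\}.
$$
In a local unit frame $\nabla=\mathrm d-iA$, and the magnetic field is the
function $b$ defined by $\mathrm dA=b\dd v$. A \emph{ground state} is a
solution of \eqref{eq:main} that minimizes
\begin{equation}\label{eq:quotient}
 \frac{\int_M(|\nabla u|^2+\lambda|u|^2)\dd v}{\|u\|_{p+1}^2}
\end{equation}
over $X\setminus\{0\}$.

The two cases of main interest have a constant field $b\equiv B>0$. On the unit
sphere $M_1=\mathbb S^2$ this is the Dirac monopole, and $2B$ must be an
integer \cite{WuYang}. On the hyperbolic plane $M_{-1}=\mathbb H^2$ the operator
$\nabla^*\nabla$ is the hyperbolic Landau Hamiltonian \cite{ComtetHouston}. The
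bottom of the spectrum is
\begin{equation}\label{eq:bottom}
 \Lambda_B=\begin{cases}
 B^2+\frac14&\text{on $\mathbb H^2$ if $B<\frac12$},\\
 B&\text{otherwise}.
 \end{cases}
\end{equation}

Without a magnetic field, rearrangement reduces the problem to an ordinary
differential equation. Uniqueness in Euclidean space is due to Kwong
\cite{Kwong}. On spheres, the range in which constants are optimal was found in
\cite{BVV,Beckner}. Mancini and Sandeep \cite{MS} treated hyperbolic space; in
dimension two their uniqueness theorem requires $\lambda\ge-2(p+1)/(p+3)^2$.
Scalar Faber--Krahn and Sobolev inequalities pass from the sphere to manifolds
of positive Ricci curvature by the comparison theorems of B\'erard and Meyer
\cite{BM} and of Ilias \cite{Ilias}.

With a field, solutions are complex valued, and replacing $u$ by $|u|$ discards
the magnetic energy. The usual proofs of symmetry are then unavailable. For a
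constant field in Euclidean space, Esteban and Lions \cite{EL} constructed
ground states, and Bonheure, Nys and Van Schaftingen \cite{BNV} proved their
symmetry and uniqueness for weak fields by perturbation. Dolbeault, Esteban,
Laptev and Loss \cite{DELL} studied the sharp constants and asked whether the
optimizers in the plane are radial. For the linear Dirichlet problem in the
plane, Erd\H os \cite{Erdos} proved that the disc minimizes the lowest magnetic
eigenvalue.

We answer the symmetry question on the two curved model surfaces, where we know
of no earlier symmetry theorem for ground states with $B\ne0$. On these surfaces
the field cannot be scaled away. On the sphere it cannot even be made small, and
every section has zeros, so one must also decide where the $2B$ vortices of a
ground state lie. The argument has three parts.

\begin{itemize}
 \item A superlevel set of $|u|$ contains no vortex, so the circulation around
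 its boundary equals the enclosed flux. This observation, and its combination
 with the coarea formula and the isoperimetric inequality, are due to Erd\H os
 \cite{Erdos}. We use it to obtain a family of lower bounds for the energy,
 indexed by a nonnegative radial function $\beta$.

 \item We choose $\beta$ as the negative logarithmic derivative of the quotient
 of a radial solution by the lowest Landau function, cut off where this quotient
 stops decreasing. This makes the lower bound sharp and allows us to follow the
 case of equality. Monotonicity of the analogous quotient for a harmonic trap
 is proved, for a different purpose, in \cite{CWZZ}.

 \item For the radial equation we use a generalized Pohozaev function and the
 two-solution argument of Shioji and Watanabe \cite{SW}; see also
 \cite{KwongLi}. The derivative of this function may change sign more than
 once. We show that it is negative wherever the function itself is nonpositive,
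 and this suffices.
\end{itemize}

To state the results, let $\kappa=\pm1$ and put
$$
 (\sn,\cs,R):=\begin{cases}(\sin r,\cos r,\pi)&\text{if }\kappa=1,\\
 (\sinh r,\cosh r,\infty)&\text{if }\kappa=-1,\end{cases}
 \qquad m(r):=\int_0^r\sn,\qquad a:=\frac{Bm}{\sn}.
$$
Thus $a=B\tan(r/2)$ or $a=B\tanh(r/2)$. Set $\phi(r):=\exp(-\int_0^ra)$. With
$\mathrm d\mathfrak m:=2\pi\sn\dd r$, define
$$
 \mathcal E[\zeta]:=\int_0^R(\zeta'^2+a^2\zeta^2)\dd\mathfrak m,\qquad
 \mathcal R:=\{\zeta\in H^1_{\rm loc}(0,R)\cap L^2(\mathfrak m):
 \ \mathcal E[\zeta]<\infty\},
$$
where $\zeta$ is real valued, and
\begin{equation}\label{eq:S}
 S=S_\kappa(B,\lambda,p):=\inf_{0\ne\zeta\in\mathcal R}
 \frac{\mathcal E[\zeta]+\lambda\|\zeta\|_2^2}{\|\zeta\|_{p+1}^2}.
\end{equation}
The corresponding radial equation is
\begin{equation}\label{eq:ode}
 -Q''-\frac{\cs}{\sn}Q'+(a^2+\lambda)Q=Q^p,\qquad Q'(0)=0,\qquad
 0<Q\in C^2([0,R))\cap\mathcal R.
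\end{equation}
For $o\in M_\kappa$, a \emph{radial frame} $e_o$ is the unit section over
$\{d(o,\cdot)<R\}$ obtained by parallel transport of a unit vector of $L_o$
along the geodesics from $o$. It is unique up to a constant phase.

We allow variable curvature and variable fields, as follows.
\begin{enumerate}[label=$\mathbf{(A)}$]
\item\label{A} The field satisfies $b\ge B>0$, and one of the following holds:
\begin{itemize}
 \item $M$ is closed, $K\ge1$ and $2B\in\mathbb N$; then $\kappa:=1$ and
 $\theta:=|M|/4\pi$;
 \item $M$ is simply connected and $K\le-1$; then $\kappa:=-1$ and $\theta:=1$.
\end{itemize}
\end{enumerate}

\begin{theorem}[Comparison and rigidity]\label{thm:comparison}
Assume \ref{A}.
\begin{enumerate}[label=(\roman*)]
 \item If $p>1$ and $\lambda>-\Lambda_B$, then $S>0$ and
 \begin{equation}\label{eq:sharp}
  \int_M(|\nabla u|^2+\lambda|u|^2)\dd v
  \ge\theta^{\frac{p-1}{p+1}}S\,\|u\|_{p+1}^2,\qquad u\in X.
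 \end{equation}
 \item A section $u\ne0$ gives equality in \eqref{eq:sharp} if and only if $M$
 is isometric to $M_\kappa$, $b\equiv B$, and $u=\zeta(d(o,\cdot))e_o$ for a
 point $o$, a radial frame $e_o$ and a positive minimizer $\zeta$ of
 \eqref{eq:S}.
 \item Let $\Omega\subset M$ be open with $|\Omega|=2\pi\theta m(\rho)$, where
 $0<\rho<R$. Then the bottom of the Dirichlet spectrum of $\nabla^*\nabla$ in
 $\Omega$ is at least the lowest Dirichlet eigenvalue of a geodesic disc of
 radius $\rho$ in $M_\kappa$ with constant field $B$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Symmetry]\label{thm:symmetry}
Let $M=\mathbb S^2$ or $M=\mathbb H^2$, $b\equiv B>0$, $p>1$ and
$\lambda>-\Lambda_B$. Then \eqref{eq:main} has a ground state, and every ground
state is of the form
$$
 u=Q(d(o,\cdot))\,e_o,
$$
where $Q$ solves \eqref{eq:ode} and $(Q/\phi)'<0$ on $(0,R)$. In particular,
$|u|$ is strictly decreasing in $d(o,\cdot)$. On $\mathbb H^2$ the section $u$
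has no zero, and on $\mathbb S^2$ its only zero is the antipode of $o$.
\end{theorem}

\begin{theorem}[Uniqueness]\label{thm:uniqueness}
In the setting of Theorem \ref{thm:symmetry}, suppose that either
$M=\mathbb H^2$, or $M=\mathbb S^2$ and $\lambda\le2B^2$. Then \eqref{eq:ode}
has exactly one solution. Hence the ground state is unique up to the choice of
$o$ and a constant phase.
\end{theorem}

Variable fields occur naturally. On a closed surface with $K\ge1$, the tangent
bundle has $b=K\ge1$. Bochner's formula and \eqref{eq:sharp} give, for every
vector field $V$,
$$
 \int_M\bigl(|\operatorname{div}V|^2+|\operatorname{curl}V|^2\bigr)\dd v
 \ge\Bigl(\frac{|M|}{4\pi}\Bigr)^{\frac{p-1}{p+1}}S_1(1,1,p)\,\|V\|_{p+1}^2 .
$$
Equality for some $V\ne0$ forces $M$ to be the unit sphere, and Theorem
\ref{thm:uniqueness} then identifies all optimizers. The same is true for the
Dirac operator on half-spinors, with $B=\lambda=\frac12$.

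\begin{remark}[Cases not covered]
Two questions are not settled here.
\begin{itemize}
 \item On the sphere with $\lambda>2B^2$ we prove symmetry, but not uniqueness
 of the profile.
 \item We do not study the endpoint $\lambda=-\Lambda_B$.
\end{itemize}
\end{remark}

Section \ref{sec:model} collects the facts needed about the radial problem and
isoperimetry. The lower bound for the magnetic energy is proved in Section
\ref{sec:level}. Theorems \ref{thm:comparison} and \ref{thm:symmetry} follow in
Section \ref{sec:symmetry}, and Theorem \ref{thm:uniqueness} in Section
\ref{sec:uniqueness}.

\medskip
\noindent\textbf{Notation.}
Norms of sections are taken with respect to $\mathrm dv$, and norms of functions
of $r$ with respect to $\mathfrak m$. We write $|D|$ for area and $|\partial D|$
for length. We often use the identities
\begin{equation}\label{eq:identities}
 (\sn a)'=B\sn,\qquad \cs'=-\kappa\sn,\qquad \cs^2+\kappa\sn^2=1,\qquad
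 \sn^2=m(1+\cs).
\end{equation}

\section{The radial problem and the isoperimetric inequality}\label{sec:model}

Lipschitz functions with compact support in $[0,R)$ are dense in $\mathcal R$.
When $\kappa=1$ this uses $a\zeta\in L^2(\mathfrak m)$ and the fact that $a$ is
comparable to $(\pi-r)^{-1}$ near $\pi$.

On $M_\kappa$ with $b\equiv B$, use polar coordinates $(r,\varphi)$ about $o$.
In a radial frame the potential is $A=Bm(r)\dd\varphi$, so $|A|=a$. Hence, for
every $\zeta\in\mathcal R$,
\begin{equation}\label{eq:radial-energy}
 \zeta(r)e_o\in X,\qquad \int_{M_\kappa}|\nabla(\zeta e_o)|^2\dd v
 =\mathcal E[\zeta].
\end{equation}

\begin{lemma}\label{lem:radial}
If $p>1$ and $\lambda>-\Lambda_B$, then $S>0$ and \eqref{eq:S} has a positive
minimizer. Every positive minimizer is a multiple of a solution of
\eqref{eq:ode}.
\end{lemma}

\begin{proof}
Let $h=k_0m/\sn$, where $k_0=B$ if $\kappa=1$ and $k_0=\max\{B,\frac12\}$ if
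$\kappa=-1$. Then $(\sn h)'=k_0\sn$. Expanding
$\int(\zeta'+h\zeta)^2\dd\mathfrak m\ge0$ and integrating by parts gives
$$
 \mathcal E[\zeta]\ge\int_0^R(k_0-h^2+a^2)\zeta^2\dd\mathfrak m
 \ge\Lambda_B\|\zeta\|_2^2 .
$$
Therefore $\mathcal E[\zeta]+\lambda\|\zeta\|_2^2$ is equivalent to
$\mathcal E[\zeta]+\|\zeta\|_2^2$. It controls the $H^1(M_\kappa)$ norm of the
radial function $\zeta$, so $S>0$.

The embedding $\mathcal R\subset L^{p+1}(\mathfrak m)$ is compact. This follows
from Rellich's theorem together with, when $\kappa=-1$, the bound
$$
 \sn(r)\zeta(r)^2\le2\int_r^\infty|\zeta\zeta'|\,\sn
 \le\mathcal E[\zeta]+\|\zeta\|_2^2 .
$$
Thus there is a nonnegative minimizer. A multiple of it solves the differential
equation in \eqref{eq:ode}. Elliptic regularity and the strong maximum principle
show that it is $C^2$ and positive on $[0,R)$, with zero derivative at $0$.
\end{proof}

We use the following classical result.

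\begin{proposition}\label{prop:iso}
Assume \ref{A}. Let $D\Subset M$ be open with smooth boundary and
$|D|=2\pi\theta m(r)$, where $0<r<R$. Then
\begin{equation}\label{eq:iso}
 |\partial D|\ge2\pi\theta\,\sn(r).
\end{equation}
If equality holds, then $D$ is isometric to a geodesic disc of radius $r$ in
$M_\kappa$, and for $\kappa=1$ the surface $M$ is the unit sphere.
\end{proposition}

For $\kappa=1$ this is the L\'evy--Gromov inequality \cite[Appendix C]{Gromov};
for its rigidity see \cite{CM}. For $\kappa=-1$ and simply connected $D$ it is
Bol's inequality $|\partial D|^2\ge4\pi|D|+|D|^2$ with its equality case
\cite{Bol,BZ}. The general case follows by filling the holes of each component,
since $x\mapsto\sqrt{4\pi x+x^2}$ is increasing and strictly subadditive.

In both cases $H^1(M)\subset L^q(M)$ continuously for $2\le q<\infty$. By the
diamagnetic inequality the same holds for $X$. Smooth compactly supported
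sections are dense in $X$ because $M$ is complete.

\section{A lower bound for the magnetic energy}\label{sec:level}

Assumption \ref{A} is in force in this section and the next.

\subsection{Flux through superlevel sets}

Call $0\ne u\in X$ \emph{regular} if it is continuous, it is smooth on
$\{u\ne0\}$, and $\{|u|\ge t\}$ is compact for every $t>0$. For such $u$ put
$$
 f:=|u|,\qquad t_*:=\max f,\qquad D_t:=\{f>t\}.
$$
On $\{f>0\}$ there is a real one-form $\omega$ such that
$\nabla u=(\mathrm df/f+i\omega)u$. If $u=fe^{i\vartheta}$ in a local frame,
then $\omega=\mathrm d\vartheta-A$. Consequently
\begin{equation}\label{eq:polar}
 |\nabla u|^2=|\mathrm df|^2+f^2|\omega|^2,\qquad \mathrm d\omega=-b\dd v .
\end{equation}
If $M$ is closed, Stokes' theorem and $b>0$ show that $u$ has a zero. So
$\inf f=0$ in both cases.

For $0<t<t_*$ define $r(t)\in(0,R)$ by
$$
 |D_t|=2\pi\theta\,m(r(t)).
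$$
Since $M$ is connected, $r$ is strictly decreasing. Its generalized inverse
$f^*:[0,R)\to[0,t_*]$ is therefore continuous and nonincreasing. It satisfies
$f^*(r(t))=t$, it tends to $0$ at $R$, and
\begin{equation}\label{eq:equi}
 \|u\|_q^q=\theta\|f^*\|_q^q,\qquad 2\le q<\infty.
\end{equation}

Call a locally Lipschitz function $\beta:[0,R)\to[0,\infty)$ \emph{admissible}
if $\beta$, $a\beta$ and $(\sn\beta)'/\sn$ are bounded, and set
\begin{equation}\label{eq:T}
 \mathcal T[\beta]:=B+\frac{(\sn\beta)'}{\sn}-2a\beta-\beta^2 .
\end{equation}

\begin{proposition}\label{prop:level}
If $u$ is regular and $\beta$ is admissible, then
\begin{equation}\label{eq:level}
 \int_M|\nabla u|^2\dd v\ge\theta\int_0^R\mathcal T[\beta]\,(f^*)^2\dd\mathfrak m .
\end{equation}
Suppose that equality holds and that $\beta>0$ on $(0,r(0+))$. Put $h:=a+\beta$.
Then:
\begin{enumerate}[label=(\alph*)]
 \item $r\in C^1(0,t_*)$, $r'(t)=-1/\bigl(t\,h(r(t))\bigr)$ and $r(t_*-)=0$;
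 \item for almost every $t\in(0,t_*)$, the set $D_t$ gives equality in
 \eqref{eq:iso}, $b=B$ on $D_t$, and on $\partial D_t$ one has
 $|\mathrm df|=t\,h(r(t))$ and $\langle\omega,\mathrm df\rangle=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: one level set.}
By Sard's theorem, almost every $t\in(0,t_*)$ is a regular value of $f$. The
regular values form an open set, on which $r$ is smooth. Fix one, and evaluate
$\sn$, $a$ and $h$ at $r(t)$. Put $P:=2\pi\theta\sn$ and define $y>0$ by the
first of the identities
$$
 \int_{\partial D_t}|\mathrm df|=Py,\qquad
 \int_{\partial D_t}\frac1{|\mathrm df|}
 =-\frac{\mathrm d}{\mathrm dt}|D_t|=P\,|r'(t)| .
$$
By the Cauchy--Schwarz inequality and \eqref{eq:iso},
\begin{equation}\label{eq:cs1}
 P^2y\,|r'(t)|\ge|\partial D_t|^2\ge P^2 .
\end{equation}

The form $\omega$ is smooth on $\overline{D_t}$. Stokes' theorem and
\eqref{eq:polar} give
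\begin{equation}\label{eq:cs2}
 Pa=B|D_t|\le\int_{D_t}b\dd v\le\int_{\partial D_t}|\omega|
 \le(Py)^{1/2}\Bigl(\int_{\partial D_t}\frac{|\omega|^2}{|\mathrm df|}\Bigr)^{1/2}.
\end{equation}
It follows that
$$
 \int_{\partial D_t}\frac{|\nabla u|^2}{|\mathrm df|}
 \ge P\Bigl(y+\frac{t^2a^2}{y}\Bigr).
$$
Now use the algebraic identity
\begin{equation}\label{eq:algebra}
\begin{aligned}
 y+\frac{t^2a^2}{y}
 ={}&2th-t^2(h^2-a^2)|r'(t)|\\
 &+\frac{(y-th)^2}{y}+t^2(h^2-a^2)\Bigl(|r'(t)|-\frac1y\Bigr).
\end{aligned}
\end{equation}
Both terms in the second line are nonnegative, by \eqref{eq:cs1} and because
$h\ge a$. This is the reason for requiring $\beta\ge0$.

\smallskip
\emph{Step 2: integration over the levels.}
Let $g_1:=\sn h$ and $g_2:=\sn(h^2-a^2)\ge0$. Admissibility gives
$|g_1'|+g_2\le C\sn$, and $g_1(0)=0$. By the coarea formula and Step 1,
\begin{equation}\label{eq:coarea}
 \int_M|\nabla u|^2\dd v\ge2\pi\theta\int_0^{t_*}
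 \bigl(2t\,g_1(r(t))-t^2g_2(r(t))\,|r'(t)|\bigr)\dd t .
\end{equation}
Fubini's theorem yields
$$
 \int_0^{t_*}2t\,g_1(r(t))\dd t=\int_0^Rg_1'\,(f^*)^2\dd r .
$$
Next let $\Gamma(\rho):=\int_0^\rho g_2(f^*)^2\dd r$. This is a bounded
nondecreasing $C^1$ function. The function $\Gamma\circ r$ is monotone, with
derivative $t^2g_2(r(t))r'(t)$ almost everywhere. Hence
\begin{equation}\label{eq:change}
 \int_0^{t_*}t^2g_2(r(t))\,|r'(t)|\dd t\le\int_0^Rg_2\,(f^*)^2\dd r .
\end{equation}
Since $g_1'-g_2=\sn\,\mathcal T[\beta]$ by \eqref{eq:identities}, we obtain
\eqref{eq:level}.

\smallskip
\emph{Step 3: equality.}
By hypothesis, $h>a$ at every point $r(t)$. So for almost every $t$ we have
$y=th$, and all inequalities in \eqref{eq:cs1} and \eqref{eq:cs2} are
equalities. From \eqref{eq:cs1}, $|\partial D_t|=P$ and $|\mathrm df|$ is
constant on $\partial D_t$, hence equal to $y$. From \eqref{eq:cs2}, $b=B$ on
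$D_t$ and $\omega$ has no normal component on $\partial D_t$. This proves (b),
and it shows that $|r'|=1/(th)$ almost everywhere.

Equality in \eqref{eq:change} forces $\Gamma\circ r$ to be absolutely continuous
and $\Gamma(r(t_*-))=0$. As $\Gamma'>0$ on $(0,r(0+))$, the function $r$ is
locally absolutely continuous and $r(t_*-)=0$. Its derivative agrees almost
everywhere with a continuous function, which gives (a).
\end{proof}

\subsection{A truncated Riccati equation}

\begin{lemma}\label{lem:riccati}
Let $W:[0,R)\to[0,\infty)$ be continuous and nonincreasing, and assume that
\begin{equation}\label{eq:form}
 \mathcal E[\zeta]+\int_0^R(\lambda-W)\zeta^2\dd\mathfrak m\ge0,
 \qquad\zeta\in\mathcal R .
\end{equation}
Then there are an admissible $\beta$ and $r_0\in[0,R]$ such that
\begin{equation}\label{eq:riccati}
\begin{aligned}
 &\beta>0,\quad\mathcal T[\beta]+\lambda=W&&\text{on }(0,r_0),\\
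 &\beta=0,\quad\mathcal T[\beta]+\lambda=B+\lambda\ge W&&\text{on }(r_0,R).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Put $\mu:=B+\lambda$, and let $w$ solve
\begin{equation}\label{eq:w}
 (\sn\phi^2w')'=\sn\phi^2(\mu-W)w,\qquad w(0)=1,\quad w'(0)=0 .
\end{equation}
By \eqref{eq:identities}, $-\sn^{-1}(\sn\phi')'+a^2\phi=B\phi$. Thus
$\psi:=\phi w$ satisfies
$$
 -\sn^{-1}(\sn\psi')'+(a^2+\lambda-W)\psi=0 .
$$
Suppose that $\psi$ has a first zero $r_1<R$. Then $\psi\mathbf 1_{[0,r_1]}$
gives equality in \eqref{eq:form}, so it solves the last equation on all of
$(0,R)$. This is impossible because $\psi'(r_1)\ne0$. Hence $w>0$ on $[0,R)$.

Consider
$$
 F(r):=-\sn\phi^2w'=\int_0^r\sn\phi^2(W-\mu)w .
$$
Since $W$ is nonincreasing, the integrand can change sign only from positive to
negative. Therefore $\{F>0\}=(0,r_0)$ for some $r_0\in[0,R]$, and $W\le\mu$ on
$(r_0,R)$. Define
$$
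 \beta:=\max\{-w'/w,\,0\}.
$$
On $(0,r_0)$, equation \eqref{eq:w} reads
\begin{equation}\label{eq:beta}
 \frac{(\sn\beta)'}{\sn}-2a\beta-\beta^2=W-\mu ,
\end{equation}
which proves \eqref{eq:riccati}.

In view of \eqref{eq:beta}, admissibility follows once $\beta$ and $a\beta$ are
bounded. This is clear if $r_0<R$, so let $r_0=R$.

If $\kappa=-1$, then $a\le B$, and \eqref{eq:beta} gives
$\beta'\ge\beta^2-C\beta-C$ for $r\ge1$. If $\beta$ exceeded a sufficiently
large constant there, it would blow up at a finite $r$. So $\beta$ is bounded.

If $\kappa=1$, then $w$ is positive and decreasing. Thus $F$ has a limit at
$\pi$, and $F/(\sn\phi^2)=-w'$ is integrable. Since $1/(\sn\phi^2)$ is not
integrable near $\pi$, the limit is zero. For $r\ge\pi/2$ the function
$\sn\phi^2w$ is decreasing, so
$$
 F(r)=\int_r^\pi\sn\phi^2(\mu-W)w\le|\mu|(\pi-r)\,(\sn\phi^2w)(r).
$$
Hence $\beta\le|\mu|(\pi-r)$, and $a\beta$ is bounded.
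\end{proof}

\section{Comparison, rigidity and symmetry}\label{sec:symmetry}

\subsection{The sharp inequalities}

\begin{proof}[Proof of Theorem \ref{thm:comparison}\,(i)]
By density we may assume that $u$ is regular. Set
\begin{equation}\label{eq:W}
 W:=S\,\|f^*\|_{p+1}^{1-p}\,(f^*)^{p-1}.
\end{equation}
H\"older's inequality gives
$\int W\zeta^2\dd\mathfrak m\le S\|\zeta\|_{p+1}^2$, so \eqref{eq:form} holds
by the definition of $S$. Let $\beta$ be given by Lemma \ref{lem:riccati}. By
Proposition \ref{prop:level} and \eqref{eq:equi},
\begin{equation}\label{eq:chain}
\begin{aligned}
 \int_M(|\nabla u|^2+\lambda|u|^2)\dd v
 &\ge\theta\int_0^R(\mathcal T[\beta]+\lambda)(f^*)^2\dd\mathfrak m
 \ge\theta\int_0^RW(f^*)^2\dd\mathfrak m\\
 &=\theta S\|f^*\|_{p+1}^2=\theta^{\frac{p-1}{p+1}}S\|u\|_{p+1}^2 .
\end{aligned}
\end{equation}
The positivity of $S$ was shown in Lemma \ref{lem:radial}.
\end{proof}

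\begin{proof}[Proof of Theorem \ref{thm:comparison}\,(iii)]
Let $\Lambda(\rho)$ be the infimum of $\mathcal E[\zeta]/\|\zeta\|_2^2$ over
$0\ne\zeta\in\mathcal R$ supported in $[0,\rho]$. By \eqref{eq:radial-energy},
$\Lambda(\rho)$ is at least the lowest eigenvalue of the model disc. So it is
enough to prove $\int|\nabla u|^2\ge\Lambda\|u\|_2^2$ for every
$\Lambda<\Lambda(\rho)$ and every $0\ne u\in C_c^\infty(\Omega;L)$.

If $\Lambda\le B$, apply \eqref{eq:level} with $\beta=0$. Otherwise solve
\eqref{eq:w} with $\mu-W$ replaced by $B-\Lambda$. Since
$\Lambda<\Lambda(\rho)$, the solution is positive on $[0,\rho]$, and it is then
decreasing there. Extend $\beta=-w'/w$ from $[0,\rho]$ to a nonnegative
Lipschitz function with compact support in $[0,R)$. Then
$\mathcal T[\beta]=\Lambda$ on $(0,\rho)$ and $f^*=0$ on $(\rho,R)$, so
\eqref{eq:level} gives the claim.
\end{proof}

\subsection{The case of equality}

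\begin{proof}[Proof of Theorem \ref{thm:comparison}\,(ii)]
The stated conditions are sufficient by \eqref{eq:radial-energy}. Conversely,
let $u\ne0$ give equality in \eqref{eq:sharp}.

\smallskip
\emph{Step 1: $u$ is regular.}
The section $u$ minimizes \eqref{eq:quotient}, so after multiplication by a
positive constant it solves \eqref{eq:main}. It lies in every $L^q$ with
$2\le q<\infty$. By elliptic regularity it is $C^2$, and it is smooth where it
does not vanish.

If $M$ is not compact, Kato's inequality gives
$-\Delta f\le(|\lambda|+f^{p-1})f$ weakly. Moser's iteration, which uses only
the embeddings $H^1(M)\subset L^q(M)$ and cutoffs built from the distance
function, gives
$$
 f(x)\le C\|f\|_{L^2(\{d(x,\cdot)<1\})}
$$
with $C$ independent of $x$. Thus $f\to0$ at infinity. So $u$ is regular, and
both inequalities in \eqref{eq:chain} are equalities.

\smallskip
\emph{Step 2: no truncation occurs.}
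Suppose that $r_0<R$. By \eqref{eq:riccati} and equality in \eqref{eq:chain}, we
have $W=B+\lambda$ wherever $r>r_0$ and $f^*>0$. By \eqref{eq:W}, $f^*$ takes at
most one positive value on $(r_0,R)$. Since it is continuous and tends to $0$,
it vanishes on $[r_0,R)$. Thus $r(0+)\le r_0$, and this also holds trivially if
$r_0=R$.

Conclusions (a) and (b) of Proposition \ref{prop:level} are therefore available.
If $r(0+)<R$, then $h(r(t))$ is bounded, and (a) gives $|r'(t)|\ge c/t$ with
$c>0$. This contradicts the boundedness of $r$. Hence $r(0+)=r_0=R$. Inverting
(a), we find
\begin{equation}\label{eq:fstar}
 f^*>0,\qquad (f^*)'=-(a+\beta)f^*,\qquad\beta>0\qquad\text{on }(0,R).
\end{equation}

\smallskip
\emph{Step 3: the superlevel sets are concentric.}
By (b) and Proposition \ref{prop:iso}, almost every $D_t$ is isometric to a disc
of radius $r(t)$ in $M_\kappa$. Since $r(t_*-)=0$, the maximum of $f$ is
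attained at a single point $o$.

On $U:=\{0<f<t_*\}$ consider the $C^1$ function $\varrho:=r\circ f$, and extend
it continuously by $\varrho(o)=0$. A point of $U$ where $\mathrm df\ne0$ is a
limit of points on level sets for which (b) holds. So $|\mathrm d\varrho|=1$ at
such a point. The continuous function $|\mathrm d\varrho|$ therefore takes only
the values $0$ and $1$, and its zero set is open. If that set were nonempty,
$f$ would be constant on an open subset of $U$, and $r$ would have a jump. Hence
$|\mathrm d\varrho|=1$ on $U$.

The integral curve of $-\operatorname{grad}\varrho$ from $x\in U$ stays in the
compact set $\{f\ge f(x)\}$ and tends to $o$ at time $\varrho(x)$. Therefore
$d(o,x)\le\varrho(x)<R$.

Conversely, follow a minimizing unit-speed geodesic from $o$ for a time
$\tau<R$. As long as $f>0$ along it, we have $\varrho\le\tau$, that is,
$f\ge f^*(\tau)>0$. So $f$ cannot vanish on this geodesic, and
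$\varrho\le d(o,\cdot)$. We conclude that
$$
 \{f>0\}=\{d(o,\cdot)<R\},\qquad f=f^*(d(o,\cdot)).
$$

\smallskip
\emph{Step 4: the metric, the field and the phase.}
If $\kappa=1$, then $M$ is the unit sphere by Proposition \ref{prop:iso}. If
$\kappa=-1$, the sets $D_t$ exhaust $M$, so $K\equiv-1$ and $M=\mathbb H^2$. In
both cases (b) and continuity give $b\equiv B$.

They also show that $\omega$ vanishes on the radial direction. Since
$\nabla(u/f)=i\omega\,u/f$, the unit section $u/f$ is parallel along the
geodesics from $o$. Thus $u=f^*(d(o,\cdot))e_o$ for a radial frame $e_o$.
Finally $|\nabla u|^2=((f^*)')^2+a^2(f^*)^2$, so $f^*$ belongs to $\mathcal R$
and minimizes \eqref{eq:S}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:symmetry}]
By Theorem \ref{thm:comparison}\,(i), \eqref{eq:radial-energy} and Lemma
\ref{lem:radial}, the infimum of \eqref{eq:quotient} equals $S$ and is attained.
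A multiple of a minimizer is a ground state. By Theorem
\ref{thm:comparison}\,(ii), every ground state has the form $Qe_o$ with $Q=f^*$.
For such a section \eqref{eq:main} reduces to \eqref{eq:ode}. By
\eqref{eq:fstar}, $(Q/\phi)'=-\beta Q/\phi<0$.
\end{proof}

\section{Uniqueness of the radial profile}\label{sec:uniqueness}

We work under the hypotheses of Theorem \ref{thm:uniqueness}. A dot denotes
$\sn\,\mathrm d/\mathrm dr$. Then
$$
 \dot\sn=\sn\cs,\qquad\dot\cs=-\kappa\sn^2,\qquad\dot m=\sn^2,
$$
and \eqref{eq:ode} becomes
\begin{equation}\label{eq:dot}
 \ddot Q=VQ-\sn^2Q^p,\qquad V:=B^2m^2+\lambda\sn^2 .
\end{equation}

\subsection{Behavior at the far end}

For $\kappa=-1$ put $k:=\frac12+(\frac14+B^2+\lambda)^{1/2}$. Since
$\Lambda_B\le B^2+\frac14$, we have $k>\frac12$.

\begin{lemma}\label{lem:decay}
Let $Q$ solve \eqref{eq:ode}. As $r\to R$,
\begin{align*}
 \dot Q/Q&\to-2B,& Q&=\sn^{2B+o(1)}&&\text{if }\kappa=1,\\
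 Q'/Q&\to-k,& Q&=\sn^{-k+o(1)}&&\text{if }\kappa=-1 .
\end{align*}
\end{lemma}

\begin{proof}
Let $z>0$ be square integrable near $+\infty$ and satisfy
$z''=(\ell^2+o(1))z$, where $\ell>0$. Then $z$ is eventually convex and
decreasing, and $v=z'/z<0$ solves $v'=\ell^2-v^2+o(1)$. Fix $\varepsilon>0$. If
$v<-\ell-\varepsilon$ at a sufficiently late point, then $v$ blows up. If
$v>-\ell+\varepsilon$ at such a point, then $v$ reaches $0$. Both are
impossible, so $z'/z\to-\ell$.

For $\kappa=1$, apply this to $z=Q$ in the variable $\sigma=\log\tan(r/2)$, for
which the dot is $\mathrm d/\mathrm d\sigma$ and $\sn=1/\cosh\sigma$. Since
$\mathcal E[Q]=2\pi\int(\dot Q^2+B^2m^2Q^2)\dd\sigma$ and $m\to2$, the function
$Q$ is in $H^1$ near $\sigma=+\infty$. By \eqref{eq:dot} we may take $\ell=2B$.

For $\kappa=-1$, we have $Q\to0$ by the pointwise bound in the proof of Lemma
\ref{lem:radial}. The square integrable function $z=\sn^{1/2}Q$ satisfies
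$$
 z''=\Bigl(\frac14-\frac1{4\sn^2}+a^2+\lambda-Q^{p-1}\Bigr)z,
$$
so we may take $\ell=k-\frac12$.
\end{proof}

\subsection{Positivity of a Pohozaev function}

Set
$$
 \gamma:=\frac4{p+3}\in(0,1),\qquad
 \nu:=\lambda-\frac{\kappa\gamma(2-\gamma)}4,\qquad Y:=B^2m^2+\nu\sn^2 .
$$
For a solution $Q$ of \eqref{eq:ode}, define
\begin{equation}\label{eq:J}
 J:=\sn^{-\gamma}\Bigl[\Bigl(\dot Q+\frac\gamma2\cs Q\Bigr)^2
 +\Bigl(\frac{\gamma^2}4-Y\Bigr)Q^2+\frac2{p+1}\sn^2Q^{p+1}\Bigr].
\end{equation}

\begin{lemma}\label{lem:pohozaev}
On $(0,R)$ one has
\begin{equation}\label{eq:Jdot}
 \dot J=-\sn^{-\gamma}GQ^2,\qquad
 G:=2B^2m^2+2(1-\gamma)\cs Y+\frac{\gamma^3}2\cs ,
\end{equation}
and $J>0$.
\end{lemma}

\begin{proof}
Let $\alpha:=\sn^{-\gamma}$. By \eqref{eq:identities},
\begin{gather*}
 \dot\alpha=-\gamma\cs\alpha,\qquad
 \ddot\alpha=\bigl(\gamma^2+\kappa\gamma(1-\gamma)\sn^2\bigr)\alpha,\\
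 \dddot\alpha=\bigl(-\gamma^3+\kappa\gamma(1-\gamma)(2-\gamma)\sn^2\bigr)\cs\alpha .
\end{gather*}
Expanding the square in \eqref{eq:J} gives
$$
 J=\alpha\dot Q^2-\dot\alpha Q\dot Q+\Bigl(\frac{\ddot\alpha}2-\alpha V\Bigr)Q^2
 +\frac2{p+1}\alpha\sn^2Q^{p+1}.
$$
We differentiate and use \eqref{eq:dot}:
$$
 \dot J=\Bigl(\frac{\dddot\alpha}2-2\dot\alpha V-\alpha\dot V\Bigr)Q^2
 +\Bigl(\frac{2(2-\gamma)}{p+1}-\gamma\Bigr)\alpha\sn^2\cs\,Q^{p+1}.
$$
The last term vanishes by the choice of $\gamma$. Substituting
$\dot V=2B^2m^2(1+\cs)+2\lambda\sn^2\cs$ yields \eqref{eq:Jdot}.

We next claim that
\begin{equation}\label{eq:implication}
 J(r)\le0\quad\Longrightarrow\quad Y(r)>0\ \text{ and }\ G(r)>0 .
\end{equation}
The first conclusion is read off from \eqref{eq:J}. It implies the second
wherever $\cs\ge0$, and this covers the hyperbolic plane and the northern
hemisphere. On the southern hemisphere write $\cs=-\tau$ with $0<\tau<1$, so
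that $m=1+\tau$. Since $\nu\le\lambda\le2B^2$,
$$
 \tau Y\le B^2(1+\tau)\,\tau(3-\tau)\le B^2(1+\tau)^2=B^2m^2 .
$$
Using $B\ge\frac12$ and $m\ge1$, we obtain
$G\ge2\gamma B^2m^2-\frac12\gamma^3\ge\frac12\gamma(1-\gamma^2)>0$. This proves
\eqref{eq:implication}.

Suppose now that $J(r_1)\le0$ for some $r_1\in(0,R)$. By \eqref{eq:Jdot} and
\eqref{eq:implication}, $J$ is negative and strictly decreasing on $(r_1,R)$. On
the other hand, $J\ge-\sn^{-\gamma}|Y|Q^2$. We reach a contradiction by showing
that this lower bound tends to zero at $R$.

If $\kappa=1$, then $Y$ is bounded and
$\sn^{-\gamma}Q^2=\sn^{4B-\gamma+o(1)}\to0$ by Lemma \ref{lem:decay}. If
$\kappa=-1$, then $m<\sn$, so $Y(r_1)>0$ implies $B^2+\nu>0$. Consequently
$$
 \frac14+B^2+\lambda>\frac14-\frac{\gamma(2-\gamma)}4=\frac{(1-\gamma)^2}4,
$$
that is, $2k>2-\gamma$. Hence
$\sn^{-\gamma}|Y|Q^2\le\sn^{2-\gamma-2k+o(1)}\to0$.
\end{proof}

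\subsection{Comparison of two solutions}

\begin{proof}[Proof of Theorem \ref{thm:uniqueness}]
Existence is given by Lemma \ref{lem:radial}. Let $Q_1\ne Q_2$ solve
\eqref{eq:ode}. By uniqueness for the initial value problem we may assume
$Q_2(0)>Q_1(0)$. Let $J_1,J_2$ be the functions \eqref{eq:J}, and put
$$
 \eta:=\frac{Q_2}{Q_1},\qquad v_i:=\frac{\dot Q_i}{Q_i},\qquad
 \mathcal W:=Q_1^2\dot\eta=Q_1Q_2(v_2-v_1),\qquad Z:=\eta^2J_1-J_2 .
$$
From \eqref{eq:ode}, \eqref{eq:Jdot} and \eqref{eq:J}, respectively,
\begin{gather}
 \mathcal W'=\sn\,Q_1Q_2\,(Q_1^{p-1}-Q_2^{p-1}),\qquad\mathcal W(0)=0,
 \label{eq:Wr}\\
 \dot Z=2\eta\dot\eta J_1,\label{eq:Zdot}\\
 Z=-\sn^{-\gamma}\eta\,\mathcal W\,(v_1+v_2+\gamma\cs)
 +\frac2{p+1}\sn^{2-\gamma}Q_2^2\,(Q_1^{p-1}-Q_2^{p-1}).\label{eq:Z}
\end{gather}
Near the origin $\mathcal W=O(r^2)$, so $Z=O(r^{2-\gamma})\to0$.

We claim that $\mathcal W<0$ on $(0,R)$. This holds near $0$ by \eqref{eq:Wr}.
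Suppose that $r_1$ is the first positive zero of $\mathcal W$. Then $\eta$
decreases on $(0,r_1)$, and \eqref{eq:Zdot} with Lemma \ref{lem:pohozaev} gives
$Z(r_1)<0$. By \eqref{eq:Z} this means $\eta(r_1)>1$. So $\eta>1$ on $[0,r_1]$,
and \eqref{eq:Wr} gives $\mathcal W(r_1)<0$, a contradiction.

Thus $\eta$ is decreasing, hence bounded, and $Z$ is negative and decreasing on
$(0,R)$. It remains to show that $Z\to0$ at $R$, which is then absurd.

If $\kappa=1$, the $v_i$ are bounded by Lemma \ref{lem:decay}, and \eqref{eq:Z}
gives $|Z|\le\sn^{4B-\gamma+o(1)}\to0$.

If $\kappa=-1$, then $v_i=O(\sn)$ and $|\mathcal W|\le\sn^{1-2k+o(1)}\to0$.
Integrating \eqref{eq:Wr} from infinity improves this to
$|\mathcal W|\le\sn^{1-(p+1)k+o(1)}$. By \eqref{eq:Z},
$$
 |Z|\le\sn^{2-\gamma-(p+1)k+o(1)}\longrightarrow0,
$$
because $2-\gamma=\frac{2(p+1)}{p+3}<\frac{p+1}2<(p+1)k$.

Hence \eqref{eq:ode} has only one solution. The assertion about ground states
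follows from Theorem \ref{thm:symmetry}.
\end{proof}

\end{document}
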